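\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Riemann solutions of arbitrary amplitude]{Stability of Riemann solutions of arbitrary amplitude for isothermal and isentropic Euler among inviscid limits of Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
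We prove that every Riemann solution of the one-dimensional isothermal Euler system is unique and stable in the class of vanishing viscosity limits of the Navier--Stokes system. Neither the waves nor the perturbations are assumed to be small, and the stability constant does not depend on time. Eo, Eun, Kang and Oh proved uniqueness and stability for a single shock of small amplitude. Our result also holds for Riemann solutions without vacuum when the pressure is $v^{-\gamma}$ and the viscosity is $v^{-\alpha}$, for all $\gamma\ge1$ and $0\le\alpha\le\gamma$. It follows from a contraction property for viscous shocks of any strength, in which each level of the shock profile has its own shift and the deformation of the profile is measured by an entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the one-dimensional barotropic Navier--Stokes system in Lagrangian mass coordinates,
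\begin{equation}\label{NS}
\left\{
\begin{aligned}
&v_t-u_x=0,\\
&u_t+p(v)_x=\nu\Big(\mu(v)\frac{u_x}{v}\Big)_x .
\end{aligned}\right.
\end{equation}
Here $v>0$ is the specific volume, $u$ is the velocity, and $\nu>0$ is the strength of the viscosity. Throughout the paper,
\begin{equation}\label{laws}
p(v)=v^{-\gamma},\qquad \mu(v)=v^{-\alpha},\qquad \gamma\ge1,\qquad 0\le\alpha\le\gamma .
\end{equation}
The gas is isothermal when $\gamma=1$, and the viscosity is constant when $\alpha=0$. The formal limit of \eqref{NS} as $\nu\to0$ is the Euler system
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\end{equation}

The relative entropy method of Dafermos \cite{Daf} and DiPerna \cite{DiP} gives the stability of Lipschitz solutions of \eqref{Euler}. Shocks of any strength are known to be stable among bounded entropy solutions that are locally BV or have strong traces; see Chen--Frid--Li \cite{CFL}, Leger--Vasseur \cite{LV} and Kang--Vasseur \cite{KV16}. For the isothermal gas, Cheng \cite{Cheng} extended this to large BV solutions. Talamini \cite{Tal} recently showed that bounded entropy solutions of genuinely nonlinear $2\times2$ systems do have strong traces. These results do not apply to the limit $\nu\to0$ in \eqref{NS}, for which no uniform pointwise bounds are available.

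Kang--Vasseur \cite{KV21,KVInv} worked directly with \eqref{NS}. By the method of $a$-contraction with shifts, they proved that a weak shock is unique and stable among inviscid limits when $\gamma>1$ and $\gamma-1\le\alpha\le\gamma$. Their theorem has been extended to two shocks \cite{KVJDE}, to a shock and a rarefaction \cite{HWWW}, to small BV solutions \cite{CKV}, and to planar shocks in two dimensions \cite{CCVW}. Eo--Eun--Kang--Oh \cite{EEKO} treated a single shock of the isothermal gas with $0\le\alpha\le1$; theirs is the work closest to ours. For $\gamma>1$, $\alpha=0$ and fixed $\nu$, Zhang--Zhao \cite{ZZ} obtained time-asymptotic stability under large perturbations when the shock is weak relative to the data.

In all the results of the last paragraph the shocks have small amplitude. Strong viscous shocks are known to be stable under small perturbations \cite{MN85,VY,HH}. However, a perturbation of fixed energy becomes arbitrarily large on the scale of the shock layer as $\nu\to0$. Moreover, Blochas--Cheng \cite{BC} showed for $\alpha=\gamma>1$ that $a$-contraction, with a weight of fixed shape and a shift depending only on time, is false for sufficiently strong shocks.

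In this paper we remove the restriction on the amplitude, and we do so for the whole Riemann problem.

\subsection{Uniqueness and stability of Riemann solutions}
Fix $U_\pm=(v_\pm,u_\pm)\in\RR^+\times\RR$, and smooth functions $\underline v,\underline u$ equal to $v_\pm,u_\pm$ for $\pm x\ge1$. As in \cite{EEKO}, we consider solutions of \eqref{NS} in the class
\begin{multline*}
\Xcal_T=\{(v,u)\mid v-\underline v,\ u-\underline u\in L^\infty(0,T;H^1(\RR)),\\
u-\underline u\in L^2(0,T;H^2(\RR)),\quad v,v^{-1}\in L^\infty((0,T)\times\RR)\}.
\end{multline*}
Let $\varphi(v)=\int_1^v k^{-\alpha-1}dk$. To a solution we associate the effective velocity $h$ of the Bresch--Desjardins entropy \cite{BD}, and we write
\[
h=u-\nu\varphi(v)_x,\qquad U=(v,h).
\]
With $Q(v)=-\int_1^vp(k)\,dk$, the relative entropy is
\begin{gather*}
\eta\big((v_1,h_1)|(v_2,h_2)\big)=Q(v_1|v_2)+\tfrac12(h_1-h_2)^2,\\
Q(v_1|v_2)=Q(v_1)-Q(v_2)+p(v_2)(v_1-v_2).
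\end{gather*}
At $v_1=0$ it is defined as a limit, which is $+\infty$. We also use the nonnegative convex function
\[
\Lambda(z)=z\log z-z+1,\qquad z\ge0 .
\]

Let $\bar U=(\bar v,\bar u)$ be the self-similar entropy solution of \eqref{Euler} with data $U_\pm$ on $\pm x>0$. We assume that it contains no vacuum, which is automatic when $\gamma=1$. Then $\bar U$ consists of a 1-wave in $\{x<0\}$ from $U_-$ to a state $U_m=(v_m,u_m)$, and a 2-wave in $\{x>0\}$ from $U_m$ to $U_+$. Each wave is a shock, a rarefaction, or trivial.

Let $\Scal\subset\{1,2\}$ be the set of families that carry a shock, and let $\s_i$, $i\in\Scal$, be the shock speeds. Given curves $X=(X_i)_{i\in\Scal}$ with $\s_iX_i(t)\ge0$, we denote by $\bar U^X$ the function obtained from $\bar U$ by moving the $i$-shock from $\s_it$ to $X_i(t)$. Rarefactions are not moved.

\begin{theorem}\label{thm:inv}
Assume \eqref{laws}, and let $\bar U$ be any Riemann solution without vacuum. There is a constant $C$, depending only on $\gamma,\alpha,U_-,U_+$, such that the following holds for every $T>0$.

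\smallskip\noindent
\textup{(i) (Uniform estimate)} Let $0<\nu\le1$, let $(v^\nu,u^\nu)\in\Xcal_T$ solve \eqref{NS}, and put
\[
\Ecal_0^\nu=\int_\RR\eta\big(U^\nu(0,x)|\bar U(0,x)\big)\,dx .
\]
Set $\delta=\nu^{1/3}$ if $\bar U$ contains a rarefaction, and $\delta=0$ otherwise. Then there are Lipschitz shifts $X_i^\nu$, with $X_i^\nu(0)=0$ and $\s_i\dot X_i^\nu\ge0$, such that for all $t\in[0,T]$,
\begin{equation}\label{uniform}
\int_\RR\eta\big(U^\nu|\bar U^{X^\nu}\big)(t,x)\,dx+\sum_{i\in\Scal}\int_0^t\Lambda\big(\dot X^\nu_i/\s_i\big)\,d\tau
\le Ce^{C\delta t}\big(\Ecal_0^\nu+\nu+\delta\big).
\end{equation}

\noindent
\textup{(ii) (Stability)} Take a sequence of such solutions with $\nu\to0$ and $\limsup\Ecal_0^\nu\le\Ecal_0<\infty$. Along a subsequence, $X_i^\nu\to X_i^\infty\in W^{1,1}(0,T)$ uniformly, and on $(0,T)\times\RR$,
\[
v^\nu\rightharpoonup v_\infty\ \text{in }\Mcal_{loc},\qquad
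h^\nu\rightharpoonup u_\infty\ \text{in }L^2_{loc},\qquad
u^\nu-h^\nu\to0\ \text{in }\mathcal D' ,
\]
where $\Mcal_{loc}$ is the space of Radon measures. If $\gamma\le\alpha+1$, in particular if $\gamma=1$, the last convergence holds in $L^1_{loc}$. The Lebesgue decomposition of $v_\infty$ has the form $v_a\,dx\,dt+v_s(t,dx)\,dt$, and for almost every $t$,
\begin{equation}\label{limit}
\int_\RR\eta\big((v_a,u_\infty)|\bar U^{X^\infty}\big)(t,x)\,dx+v_s(t,\RR)\le C\Ecal_0 .
\end{equation}
Moreover, for $i\in\Scal$ and all $t\in[0,T]$,
\begin{equation}\label{shift}
\int_0^T\Lambda\big(\dot X_i^\infty/\s_i\big)\,d\tau\le C\Ecal_0,\qquad
|X_i^\infty(t)-\s_it|\le C\big(\sqrt{t\Ecal_0}+\Ecal_0\big).
\end{equation}

\noindent
\textup{(iii) (Uniqueness)} If $\Ecal_0=0$, then $(v_\infty,u_\infty)=\bar U$, and along the whole sequence
\[
\sup_{0\le t\le T}\int_\RR\eta(U^\nu|\bar U)(t,x)\,dx\longrightarrow0 .
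\]
\end{theorem}

\begin{remark}
(1) Every datum $U^0$ with $\Ecal_0=\int\eta(U^0|\bar U(0))\,dx<\infty$ can be approximated by smooth data with $\Ecal_0^\nu\to\Ecal_0$. One truncates $U^0$ in space and in range, and then mollifies slowly enough that $\nu\varphi(v_0^\nu)_x\to0$ in $L^2$. The theorem applies to any solutions in $\Xcal_T$, and we prove no new existence result. For global existence, see \cite{EEKO} when $\gamma=1$. When $\gamma>1$, see \cite{MV} for $\alpha<1/2$ and \cite{KVex} for $\alpha\ge\gamma-1$.

(2) Take $\gamma=1$ and a single shock. By \eqref{tri} below, the well-prepared data of \cite{EEKO} satisfy $\limsup\Ecal_0^\nu\le C\Ecal_0$. Also, the left side of \eqref{limit} is comparable to the relative entropy of measures used there. Thus \cite[Theorem 1.3]{EEKO} holds for shocks of every amplitude. In addition, the limiting shift is absolutely continuous rather than only BV, and its dependence on time is explicit.

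(3) We do not treat interacting waves. In particular, we do not prove convergence to the general large BV solutions of Nishida \cite{Nish}.
\end{remark}

\subsection{Contraction property for viscous shocks of any strength}
Because of the symmetry $(x,u)\mapsto(-x,-u)$, we state the next two results for a 2-shock. Thus $v_-<v_+$, $\s>0$, and
\begin{equation}\label{RH}
u_+-u_-=-\s(v_+-v_-),\qquad p(v_+)-p(v_-)=\s(u_+-u_-).
\end{equation}
For $k\in[v_-,v_+]$, define
\begin{gather*}
\hat u(k)=u_--\s(k-v_-),\qquad \hat h(k)=u_-+\frac{p(k)-p(v_-)}{\s},\\
\hat U(k)=(k,\hat h(k)),\qquad g(k)=\hat u(k)-\hat h(k).
\end{gather*}
Then $g''<0$ and $g(v_\pm)=0$. The viscous shock is $(\tilde v,\hat u(\tilde v))(x-\s t)$, where $\tilde v$ increases from $v_-$ to $v_+$ and solves
\begin{equation}\label{profile}
\nu\varphi(\tilde v)'=g(\tilde v).
\end{equation}
In the variables $(v,h)$ its profile is $\tilde U=\hat U(\tilde v)$.

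We compare a solution with deformed profiles $\hat U(s)$. A \emph{layer} is a nondecreasing Lipschitz function $s:\RR\to[v_-,v_+]$ that equals $v_\pm$ for $\pm x$ large. Its failure to satisfy \eqref{profile} is measured by
\[
\Pcal(s)=\int_{\{v_-<s<v_+\}}g(s)\,\Lambda\Big(\frac{\nu\varphi(s)_x}{g(s)}\Big)\,dx\ \ge0 .
\]
Put
\[
\beta=\alpha+\gamma,\qquad \kappa=\gamma/\beta\in[\tfrac12,1],
\]
and
\begin{equation}\label{func}
\Fcal(U,s)=\int_\RR\frac{\eta(U|\hat U(s))}{p(s)}\,dx+\frac{\kappa}{\s}\,\Pcal(s).
\end{equation}

\begin{theorem}\label{thm:con}
Assume \eqref{laws} and \eqref{RH}. Let $\nu>0$, let $(v,u)\in\Xcal_T$ solve \eqref{NS}, and let $s_0$ be a smooth layer. There is a Lipschitz solution of
\begin{equation}\label{transport}
s_t+\s\Big(\frac sv\Big)^{\beta}s_x=0,\qquad s(0,\cdot)=s_0,
\end{equation}
such that each $s(t,\cdot)$ is a layer and, with $q=s/v$, for all $t\in[0,T]$,
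\[
\Fcal(U(t),s(t))+\int_0^t\!\!\int_\RR\Big(\nu\gamma v^{-\alpha}q^{\gamma-2}q_x^2+\kappa\s s_x\Lambda(q^\beta)\Big)dx\,d\tau\le\Fcal(U(0),s_0).
\]
\end{theorem}

At the price of a constant factor, the deformation can be replaced by a translation. Thus viscous shocks of any strength are stable, uniformly in time, under perturbations of any size.

\begin{theorem}\label{thm:vis}
Assume \eqref{laws} and \eqref{RH}. There is $C=C(\gamma,\alpha,v_-,v_+)$ with the following property. For all $\nu,T>0$ and every solution $(v,u)\in\Xcal_T$ of \eqref{NS}, there is a nondecreasing Lipschitz shift $X$, with $X(0)=0$, such that for all $t\in[0,T]$,
\[
\int_\RR\eta\big(U(t,x)|\tilde U(x-X(t))\big)dx+\int_0^t\Lambda(\dot X/\s)\,d\tau
\le C\int_\RR\eta\big(U(0,x)|\tilde U(x)\big)dx .
\]
\end{theorem}

The weighted relative entropy in the variables $(v,h)$, and the maximization in $h$, come from Kang--Vasseur \cite{KV21,KVInv}. A shift depending on space was used by Kang--Vasseur--Wang \cite{KVW} for small perturbations of large scalar shocks; there it solves a parabolic equation. The new ingredient is the combination of the weight $1/p(s)$, the transport law \eqref{transport} and the functional $\Pcal$. The time derivative of $\Pcal$ cancels the part of the viscous term that has no sign, and what remains is nonpositive pointwise. We therefore need neither an expansion in the shock strength nor a Poincar\'e inequality.

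\section{Proof of Theorem \ref{thm:con}: Contraction Property}

Below, $C$ and $c$ are positive constants depending only on $\gamma$, $\alpha$ and the end states.

\subsection{Preliminaries}
\subsubsection{The system for the effective velocity}
Since $\mu(v)u_x/v=\varphi(v)_t$, system \eqref{NS} can be written as
\begin{equation}\label{vh}
v_t=u_x,\qquad h_t=-p(v)_x,\qquad u-h=\nu\varphi(v)_x .
\end{equation}
For a solution in $\Xcal_T$, the functions $v_t,v_x,h_t$ belong to $L^\infty(0,T;L^2)$. Also $v_t\in L^2(0,T;L^\infty)$, and $v$ is continuous on $[0,T]\times\RR$.

\subsubsection{Estimates on the relative quantities}
From $\log\sqrt z\ge1-1/\sqrt z$ we obtain
\begin{equation}\label{Lam}
(\sqrt z-1)^2\le\Lambda(z),\qquad\text{and hence}\qquad |z-1|\le\Lambda(z)+2\sqrt{\Lambda(z)} .
\end{equation}
Fix an interval $[v_\flat,v_\sharp]\subset(0,\infty)$ containing the volumes of all the constant states under consideration. Put
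\[
\Theta(z)=\sqrt{1+z^2}-1,\qquad Q_\flat(v)=Q(v|v_\flat)\mathbf 1_{\{v<v_\flat\}} .
\]
Both functions are convex.

\begin{lemma}
For $v>0$ and $k\in[v_\flat,v_\sharp]$,
\begin{equation}\label{equiv}
c\,Q(v|k)\le\Theta(v-k)+Q_\flat(v)\le C\,Q(v|k),\qquad v\mathbf 1_{\{v\ge2v_\sharp\}}\le C\,Q(v|k).
\end{equation}
If the first components of $V$ and $W$ lie in $[v_\flat,v_\sharp]$, then for every $U$,
\begin{equation}\label{tri}
\eta(U|V)\le C\eta(U|W)+C|V-W|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $Q_\flat(v)\le Q(v|k)$, because $\partial_kQ(v|k)=p'(k)(v-k)\ge0$ for $k\ge v$. If $v\ge v_\flat/2$, both $Q(v|k)$ and $\Theta(v-k)$ are comparable to $\min(|v-k|,|v-k|^2)$. If $v<v_\flat/2$, then $\Theta(v-k)$ is comparable to $1$, $Q(v|k)\ge c$, and $Q(v|k)-Q_\flat(v)$ is bounded. This proves \eqref{equiv}. Inequality \eqref{tri} follows from \eqref{equiv} and $\Theta(z+z')\le C\Theta(z)+C|z'|^2$.
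\end{proof}

\subsubsection{Properties of layers}
For a layer $s$ we write $n=\nu\varphi(s)_x\ge0$. Then $\int n\,dx=\nu(\varphi(v_+)-\varphi(v_-))$. The substitution $k=s(x)$ gives
\begin{equation}\label{Pform}
\Pcal(s)=\int_\RR\big(n\log n+g(s)\big)dx-\nu\int_{v_-}^{v_+}\big(1+\log g(k)\big)\varphi'(k)\,dk .
\end{equation}
The last integral is finite, since $g$ has simple zeros, and it does not depend on $s$. By \eqref{Lam},
\begin{equation}\label{Hell}
\big\|\sqrt n-\sqrt{g(s)}\big\|_{L^2}^2\le\Pcal(s).
\end{equation}
Let $\bar s(x)=v_\pm$ for $\pm x>0$. We define the centre of $s$ by
\[
Y[s]=\frac1{v_+-v_-}\int_\RR(\bar s-s)\,dx .
\]

\begin{lemma}\label{lem:step}
Every layer satisfies $\|s-\bar s(\cdot-Y[s])\|_{L^1}\le C(\Pcal(s)+\nu)$.
\end{lemma}

\begin{proof}
Choose $x_0$ with $s(x_0)=(v_-+v_+)/2$. By concavity, $g(k)\ge c\min(k-v_-,v_+-k)$. Together with \eqref{Hell}, this gives
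\[
\|s-\bar s(\cdot-x_0)\|_{L^1}\le C\int_\RR g(s)\,dx\le C(\Pcal(s)+\nu).
\]
It remains to note that $(v_+-v_-)|Y[s]-x_0|\le\|s-\bar s(\cdot-x_0)\|_{L^1}$.
\end{proof}

\subsection{Construction of the moving layer}
We write $\ell=q^\beta=(s/v)^\beta$, so that the speed in \eqref{transport} is $\s\ell$.

\begin{lemma}\label{lem:tr}
Let $(v,u)\in\Xcal_T$ solve \eqref{NS}, with any far-field states, and let $s_0$ be a smooth layer. Then \eqref{transport} has a Lipschitz solution such that each $s(t,\cdot)$ is a layer and
\begin{equation}\label{Pevol}
\Pcal(s(t))+\s\int_0^t\!\!\int_\RR\big(n-g(s)\big)\ell_x\,dx\,d\tau\le\Pcal(s_0),\qquad 0\le t\le T.
\end{equation}
If $s_0=v_-$ on $(-\infty,0]$, the same is true of $s(t,\cdot)$. The centre $Y(t)=Y[s(t)]$ is Lipschitz and nondecreasing, and for almost every $t$,
\begin{equation}\label{Jensen}
(v_+-v_-)\Lambda(\dot Y/\s)\le\int_\RR s_x\Lambda(\ell)\,dx .
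\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: smooth coefficients.} Suppose first that $v$ is any smooth function with bounded derivatives and with positive upper and lower bounds. Define $x(t,z)$ by
\[
\partial_tx=\s\, s_0(z)^\beta\, v(t,x)^{-\beta},\qquad x(0,z)=z .
\]
The Jacobian $J=\partial_zx$ satisfies
\[
\partial_tJ=\s s_0^\beta\,(v^{-\beta})_x\,J+\s(s_0^\beta)'\,v^{-\beta},\qquad J(0,z)=1 .
\]
The last term in the equation is nonnegative, so $J>0$. Since $x-z$ is bounded, $z\mapsto x(t,z)$ is a diffeomorphism of $\RR$. The formula $s(t,x(t,z))=s_0(z)$ defines a smooth solution of \eqref{transport}, and each $s(t,\cdot)$ is a layer.

Let $j=-s_t=\s\ell s_x\ge0$. Differentiating \eqref{transport} in $t$ gives
\[
j_t+\s\ell j_x=-\beta\frac{j^2}{s}-\beta\frac{v_t}{v}\,j .
\]
Therefore
\begin{equation}\label{Lip}
\|j(t)\|_{L^\infty}\le\|j(0)\|_{L^\infty}\exp\Big(\beta\int_0^t\|v_t/v\|_{L^\infty}\,d\tau\Big).
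\end{equation}

Along the flow we have $nJ=n(0,z)$ and $\partial_t\log J=\s\ell_x$. Also $g(s)_t=-\s\ell\, g(s)_x$. Hence
\[
\frac d{dt}\int_\RR n\log n\,dx=-\s\int_\RR n\,\ell_x\,dx,\qquad
\frac d{dt}\int_\RR g(s)\,dx=\s\int_\RR g(s)\,\ell_x\,dx .
\]
By \eqref{Pform}, we obtain \eqref{Pevol} with equality.

\smallskip
\emph{Step 2: approximation.} Now let $v$ be as in the statement. Extend it by $v(0,\cdot)$ for $t<0$ and by $v(T,\cdot)$ for $t>T$, and let $v^\e$ be a mollification in $(t,x)$. The functions $v^\e$ have the same upper and lower bounds as $v$, and $v^\e_t$ is bounded in $L^1(0,T;L^\infty)$. Moreover, $v^\e\to v$ locally uniformly and $v^\e_x\to v_x$ in $L^2((0,T)\times\RR)$.

By \eqref{Lip}, the corresponding solutions $s^\e$ are Lipschitz uniformly in $\e$. Their derivatives are supported in a fixed bounded set. Along a subsequence, $s^\e\to s$ uniformly, and the derivatives converge weakly-$*$ in $L^\infty$. Thus $s$ solves \eqref{transport} almost everywhere and consists of layers. The assertion about $(-\infty,0]$ holds because all characteristics move to the right.

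For each $t$, formula \eqref{Pform} and the convexity of $n\log n$ give $\Pcal(s(t))\le\liminf\Pcal(s^\e(t))$. Next,
\[
\big(n-g(s)\big)\ell_x=\frac{\nu\beta\varphi'(s)\ell}{s}\,s_x^2-\frac{\beta\ell}{v}\,n\,v_x-g(s)\,\ell_x .
\]
The space-time integral of the first term is lower semicontinuous along the approximation, because its coefficient is positive and converges locally uniformly. The integrals of the other two terms converge, because each pairs a weakly convergent factor with a strongly convergent one in $L^2$. This proves \eqref{Pevol}.

Finally, $(v_+-v_-)\dot Y=-\int s_t\,dx=\s\int\ell s_x\,dx$. Jensen's inequality for the probability measure $s_x\,dx/(v_+-v_-)$ gives \eqref{Jensen}.
\end{proof}

\subsection{Relative entropy method}
Let $s$ be given by Lemma \ref{lem:tr}. We use the notation
\begin{gather*}
a=\frac1{p(s)}=s^\gamma,\qquad M=\frac{p(s)}{\s},\qquad w=h-\hat h(s),\\
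y=\frac{p(v)}{p(s)}=q^\gamma=\ell^\kappa,\qquad R=\kappa(\ell-1)-(y-1),\qquad D=\nu\gamma v^{-\alpha}q^{\gamma-2}q_x^2 .
\end{gather*}

\begin{lemma}\label{lem:id}
Almost everywhere,
\begin{multline}\label{identity}
\partial_t\big[a\,\eta(U|\hat U(s))\big]+\partial_x\big[(y-1)(u-\hat u(s))-g(s)R\big]\\
=-D+\kappa\big(n-g(s)\big)\ell_x+\s(G_1+a_xG_2),
\end{multline}
where
\begin{align*}
G_1&=\kappa(\ell-1)s_x-\ell a_x\big(Q(v)-Q(s)\big),\\
G_2&=M(y-\ell)w-\tfrac12\ell w^2-M^2R .
\end{align*}
\end{lemma}

\begin{proof}
Regard
\[
F=a\,\eta(U|\hat U(s))=a\big(\tfrac12w^2+Q(v)-Q(s)\big)+v-s
\]
as a function of $(v,h,s)$. Since $a\,p(s)=1$ and $-a\,\hat h'(s)=a'(s)M$, we have
\[
F_v=1-y,\qquad F_h=aw,\qquad F_s=a'(s)\big(\tfrac12w^2+Mw+Q(v)-Q(s)\big).
\]
By \eqref{vh} and \eqref{transport},
\[
\partial_tF=(1-y)u_x-aw\,p(v)_x-\s\ell a_x\big(\tfrac12w^2+Mw+Q(v)-Q(s)\big).
\]
We insert the three identities
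\[
a\,p(v)_x=y_x-\s Mya_x,\qquad \hat u(s)_x=-\s s_x,\qquad u-\hat u(s)-w=\nu\varphi(v)_x-g(s).
\]
This gives
\begin{equation}\label{id1}
\begin{aligned}
&\partial_tF+\partial_x\big[(y-1)(u-\hat u(s))\big]\\
&\quad=\big(\nu\varphi(v)_x-g(s)\big)y_x+\s(y-1)s_x\\
&\qquad+\s a_x\Big[M(y-\ell)w-\tfrac12\ell w^2-\ell\big(Q(v)-Q(s)\big)\Big].
\end{aligned}
\end{equation}

Since $v=s/q$,
\begin{equation}\label{split}
\nu\varphi(v)_x=q^\alpha n-\nu v^{-\alpha}\frac{q_x}{q}.
\end{equation}
Also $q^\alpha y_x=\kappa\ell_x$. Hence
\[
\big(\nu\varphi(v)_x-g(s)\big)y_x=-D+\kappa\big(n-g(s)\big)\ell_x+g(s)R_x .
\]
Finally, $g'=-\s-p'/\s$ and $p'(s)s_x=-\s^2M^2a_x$, so that
\[
g(s)R_x=\partial_x\big[g(s)R\big]+\s Rs_x-\s M^2Ra_x .
\]
Substituting the last two formulas in \eqref{id1}, and using $y-1+R=\kappa(\ell-1)$, we obtain \eqref{identity}.
\end{proof}

The next lemma is the step that dictates the range \eqref{laws}.

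\begin{lemma}\label{lem:sign}
We have $G_1\le-\kappa s_x\Lambda(\ell)$ and $G_2\le0$.
\end{lemma}

\begin{proof}
Since $\gamma\ge1$, for every $q>0$,
\[
Q(v)-Q(s)=s^{1-\gamma}\int_1^qz^{\gamma-2}dz\ge s^{1-\gamma}\log q .
\]
As $a_x=\gamma s^{\gamma-1}s_x\ge0$, it follows that $a_x(Q(v)-Q(s))\ge\kappa s_x\log\ell$. This is the bound on $G_1$.

Maximizing $G_2$ over $w\in\RR$ and using $y=\ell^\kappa$, we find
\[
G_2\le M^2\Big[\frac{(y-\ell)^2}{2\ell}-R\Big]=\frac{M^2}{2}\Big[\ell^{2\kappa-1}-1-(2\kappa-1)(\ell-1)\Big].
\]
The condition $0\le\alpha\le\gamma$ means that $0\le2\kappa-1\le1$. So $\ell\mapsto\ell^{2\kappa-1}$ is concave, and the last bracket is nonpositive.
\end{proof}

\subsection{Main proposition}
For composite waves we need the contraction on a half-line as well. Let $\Fcal_I$ be the functional \eqref{func} with its first integral restricted to an interval $I$.

\begin{proposition}\label{prop:main}
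Assume \eqref{RH}, and let $(v,u)$ and $s$ be as in Lemma \ref{lem:tr}. Consider one of the following two cases.
\begin{enumerate}
\item $I=\RR$, the far-field states of $(v,u)$ are $U_\pm$, and $B(t)=0$.
\item $I=(0,\infty)$, the state of $(v,u)$ at $+\infty$ is $U_+$, $s_0=v_-$ on $(-\infty,0]$, and
\[
B(t)=\frac1{p(v_-)}\int_0^t\big[(p(v)-p(v_-))(u-u_-)\big](\tau,0)\,d\tau .
\]
\end{enumerate}
Then, for all $t\in[0,T]$,
\[
\Fcal_I(U(t),s(t))+\int_0^t\!\!\int_I\big(D+\kappa\s s_x\Lambda(\ell)\big)dx\,d\tau\le\Fcal_I(U(0),s_0)+B(t).
\]
\end{proposition}

\begin{proof}
The functions $v-s$ and $w$ belong to $H^1(0,T;L^2(I))$. The functions $y-1$, $R$ and $u-\hat u(s)$ belong to $L^\infty(0,T;H^1(I))$. The derivatives of $s$ are bounded and have bounded support. We may therefore integrate \eqref{identity} over $(0,t)\times I$.

The flux vanishes at infinity. In case (2) we have $s=v_-$ and $g(s)=0$ at $x=0$, so the flux there contributes $B(t)$. Now add $\kappa/\s$ times \eqref{Pevol}. The terms containing $(n-g(s))\ell_x$ cancel, and Lemma \ref{lem:sign} gives the result.
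\end{proof}

Case (1) is Theorem \ref{thm:con}. \qed

\section{Proof of Theorem \ref{thm:vis}: Stability of Viscous Shocks}

The statement is invariant under translation in $x$ and under the scaling $(t,x)\mapsto(t/\nu,x/\nu)$. We may thus take $\nu=1$ and $Y[\tilde v]=0$. Since $g'(v_\pm)\ne0$, both $\tilde v-\bar s$ and $\tilde v'$ decay exponentially.

\begin{lemma}\label{lem:rigid}
Every layer satisfies $\|s-\tilde v(\cdot-Y[s])\|_{L^2}^2\le C\Pcal(s)$.
\end{lemma}

\begin{proof}
Let $N=\|n-g(s)\|_{L^1}$. By \eqref{Hell} and $\int n\,dx\le C$,
\begin{equation}\label{N}
N\le\Pcal(s)+C\sqrt{\Pcal(s)} .
\end{equation}
Let $v_*$ be the maximum point of $g$. Translating $s$, we may assume $s(0)=v_*$. Let $v^\circ$ be the translate of $\tilde v$ with $v^\circ(0)=v_*$. By \eqref{profile}, the function $z=\varphi(s)-\varphi(v^\circ)$ satisfies
\[
z(0)=0,\qquad z'=\big(n-g(s)\big)+g(s)-g(v^\circ).
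\]
For $x>0$, both $s$ and $v^\circ$ lie in $[v_*,v_+]$, where $g$ decreases. For $x<0$, both lie in $[v_-,v_*]$, where $g$ increases. Therefore
\[
\operatorname{sgn}(x)\,|z|'+|g(s)-g(v^\circ)|\le|n-g(s)|\qquad\text{a.e.}
\]
Integration gives $\|s-v^\circ\|_{L^\infty}+\|g(s)-g(v^\circ)\|_{L^1}\le CN$.

We have $|g'(k)|\ge c|k-v_*|$, and $|v^\circ-v_*|\ge c$ for $|x|\ge1$. Since $s$ and $v^\circ$ lie on the same side of $v_*$, it follows that $|g(s)-g(v^\circ)|\ge c|s-v^\circ|$ for $|x|\ge1$. Thus $\|s-v^\circ\|_{L^1}\le CN$, and consequently $|Y[s]-Y[v^\circ]|\le CN$.

The function $s-\tilde v(\cdot-Y[s])$ is therefore bounded by $CN$ in $L^1$ and by $C\min(1,N)$ in $L^\infty$. By \eqref{N}, $N\min(1,N)\le C\Pcal(s)$.
\end{proof}

We next approximate $\tilde v$ by smooth layers. Let $0\le\chi\in C_c^\infty(\RR)$ equal $1$ near $0$. Define $s_0^L$ by
\[
\varphi(s_0^L)'=c_L\,\chi(x/L)\,\varphi(\tilde v)',\qquad s_0^L(\pm\infty)=v_\pm ,
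\]
where $c_L$ is the normalizing constant. As $L\to\infty$ we have $c_L\to1$, and exponential decay gives $s_0^L-\tilde v\to0$ in $L^1$. Formula \eqref{Pform} also holds for $\tilde v$, so dominated convergence gives $\Pcal(s_0^L)\to\Pcal(\tilde v)=0$. After a translation of size $o(1)$, we may assume $Y[s_0^L]=0$. By \eqref{tri},
\[
\Fcal(U(0),s_0^L)\le C\int_\RR\eta(U(0)|\tilde U)\,dx+o(1).
\]

Let $s^L$ be the layer of Theorem \ref{thm:con} starting from $s_0^L$, and put $X_L(t)=Y[s^L(t)]$. That theorem, Lemma \ref{lem:rigid}, \eqref{tri} and \eqref{Jensen} give, uniformly in $t\in[0,T]$,
\[
\int_\RR\eta\big(U(t)|\tilde U(\cdot-X_L(t))\big)dx+\int_0^t\Lambda(\dot X_L/\s)\,d\tau\le C\int_\RR\eta(U(0)|\tilde U)\,dx+o(1).
\]
If $U(0)\ne\tilde U$, take $X=X_L$ with $L$ large. If $U(0)=\tilde U$, then $X_L(t)\to\s t$ by \eqref{Lam}, and \eqref{tri} shows that the theorem holds with $X(t)=\s t$. \qed

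\section{Proof of Theorem \ref{thm:inv}: Inviscid Limits and Stability}

In mass coordinates the two waves stay on opposite sides of $x=0$, and so do the layers that we attach to them. We estimate each half-line separately. The two estimates are coupled only through
\[
\Bcal(t)=\int_0^t\big[(p(v)-p(v_m))(u-u_m)\big](\tau,0)\,d\tau .
\]
We omit the superscript $\nu$ until Section \ref{sec:limit}.

\subsection{The half-line of a shock}
Suppose that the 2-wave is a shock. Fix a smooth layer $S$ from $v_m$ to $v_+$ with $S'$ supported in $[0,1]$, and let $s_0(x)=S(x/\nu)$. By scaling, $\Pcal(s_0)\le C\nu$ and $0\le Y[s_0]\le\nu$.

Apply Proposition \ref{prop:main}(2) with $U_m$ in place of $U_-$, and put
\[
\Lcal_2(t)=p(v_m)\,\Fcal_{(0,\infty)}(U(t),s(t)),\qquad X_2(t)=Y[s(t)]-Y[s_0].
\]
Then
\begin{equation}\label{half-s}
\Lcal_2(t)+c\int_0^t\!\!\int_0^\infty\big(D+|s_x|\Lambda(\ell)\big)dx\,d\tau\le\Lcal_2(0)+\Bcal(t).
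\end{equation}
By \eqref{tri} and Lemma \ref{lem:step},
\begin{equation}\label{compare}
\begin{gathered}
\Lcal_2(0)\le C(\Ecal_0^\nu+\nu+\delta),\\
\int_0^\infty\eta(U|\bar U^X)(t,x)\,dx\le C(\Lcal_2(t)+\nu+\delta).
\end{gathered}
\end{equation}
By \eqref{Lam}, $q^\alpha\le1+\ell\le C(1+\Lambda(\ell))$. Hence \eqref{split} gives
\begin{equation}\label{u-h}
|u-h|\le C\nu|s_x|\big(1+\Lambda(\ell)\big)+C\big(\nu v^{\gamma-\alpha}D\big)^{1/2}.
\end{equation}

\subsection{The half-line of a rarefaction}
Suppose that the 2-wave is a rarefaction, so that $\delta=\nu^{1/3}$. We smooth it by means of Burgers' equation, as in \cite{MN86}. Let $\lambda(v)=\sqrt{-p'(v)}$. Fix a smooth nondecreasing function $\omega_0$ equal to $\lambda(v_m)$ on $(-\infty,0]$ and to $\lambda(v_+)$ on $[1,\infty)$. Let $\omega$ solve
\[
\omega_t+\omega\omega_x=0,\qquad \omega(0,x)=\omega_0(x/\delta),
\]
and define $U^r=(v^r,u^r)$ by
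\[
\lambda(v^r)=\omega,\qquad u^r=u_m+\int_{v^r}^{v_m}\lambda(k)\,dk .
\]
Then $U^r$ is a smooth solution of \eqref{Euler}, it equals $U_m$ for $x\le0$, and $u_x^r\ge0$.

Write $f=\omega(0,\cdot)$. Along characteristics, $\omega_x=f'/(1+tf')$ and $\omega_{xx}=f''/(1+tf')^3$. Moreover, $\omega$ lies between the centred fan and its translate by $\delta$. Consequently, for all $t\ge0$,
\begin{equation}\label{rare}
\|U^r-\bar U\|_{L^2(0,\infty)}^2\le C\delta,\quad
\|p(v^r)_x\|_{L^2}^2\le\frac C\delta,\quad
\|p(v^r)_{xx}\|_{L^\infty}\le\frac C{\delta^2}.
\end{equation}

On this half-line we set
\[
D=-\nu\varphi(v)_x\,p(v)_x=\nu\gamma v^{-\beta-2}v_x^2,\qquad \Lcal_2(t)=\int_0^\infty\eta(U|U^r)\,dx .
\]
Then $|u-h|^2=\nu v^{\gamma-\alpha}D/\gamma$, so \eqref{u-h} holds without its first term. The bounds \eqref{compare} follow from \eqref{tri} and \eqref{rare}.

By \eqref{vh} and \eqref{Euler},
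\begin{multline*}
\partial_t\eta(U|U^r)+\partial_x\big[(p(v)-p(v^r))(u-u^r)\big]\\
=-u^r_x\big[p(v)-p(v^r)-p'(v^r)(v-v^r)\big]-D-\nu\varphi(v)_x\,p(v^r)_x .
\end{multline*}
The first term on the right is nonpositive, since $p$ is convex. We split the last term according to the size of $v$. On $\{v\le2v_\sharp\}$, Young's inequality bounds it by $\frac12D+C\nu|p(v^r)_x|^2$. On the complement we use
\begin{equation}\label{zeta}
\zeta=\big(\varphi(v)-\varphi(2v_\sharp)\big)_+,\qquad 0\le\zeta\le Cv\mathbf 1_{\{v>2v_\sharp\}} .
\end{equation}
An integration by parts, \eqref{equiv} and \eqref{rare} give
\[
-\nu\int_0^\infty\mathbf 1_{\{v>2v_\sharp\}}\varphi(v)_x\,p(v^r)_x\,dx
=\nu\int_0^\infty\zeta\,p(v^r)_{xx}\,dx\le\frac{C\nu}{\delta^2}\,\Lcal_2 .
\]
Since $\nu=\delta^3$, we conclude that
\begin{equation}\label{half-r}
\Lcal_2(t)+\frac12\int_0^t\!\!\int_0^\infty D\,dx\,d\tau\le\Lcal_2(0)+\Bcal(t)+C\delta\int_0^t(\Lcal_2+\delta)\,d\tau .
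\end{equation}

If the 2-wave is trivial, we take $U^r=U_m$. The same computation then gives \eqref{half-r} without its last term.

\subsection{The uniform estimate}
The reflection $(x,u)\mapsto(-x,-u)$ turns the 1-wave into a 2-wave and changes $\Bcal$ into $-\Bcal$. It provides a functional $\Lcal_1$ on $(-\infty,0)$, and a shift $X_1$ if $1\in\Scal$. These satisfy the preceding estimates with $-\Bcal$ in place of $\Bcal$.

When we add the two half-line inequalities, $\Bcal$ cancels. Gronwall's lemma and \eqref{compare} then yield
\begin{equation}\label{total}
\Lcal_1(t)+\Lcal_2(t)+\int_0^t\!\!\int_\RR\big(D+|s_x|\Lambda(\ell)\big)dx\,d\tau\le Ce^{C\delta t}(\Ecal_0^\nu+\nu+\delta).
\end{equation}
Here the term with $s_x$ is present only on half-lines that carry a shock. Estimate \eqref{uniform} follows from \eqref{total}, \eqref{compare} and \eqref{Jensen}. This proves (i).

\subsection{Passage to the limit}\label{sec:limit}
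Under the assumptions of (ii), the right sides of \eqref{uniform} and \eqref{total} are at most $C\Ecal_0+o(1)$, uniformly on $[0,T]$. The constant $C$ does not depend on $T$.

\smallskip
\emph{Step 1: the shifts.} Since $\Lambda$ is superlinear, the derivatives $\dot X_i^\nu$ are equi-integrable. Along a subsequence they converge weakly in $L^1(0,T)$, and $X_i^\nu\to X_i^\infty\in W^{1,1}(0,T)$ uniformly. The convexity of $\Lambda$ gives the first bound in \eqref{shift}. The second follows from \eqref{Lam} and the Cauchy--Schwarz inequality. We also have $\bar U^{X^\nu}-\bar U^{X^\infty}\to0$ in $L^\infty(0,T;L^1\cap L^2)$.

\smallskip
\emph{Step 2: the weak limits.} By \eqref{uniform} and \eqref{equiv}, $v^\nu$ is bounded in $L^\infty(0,T;L^1_{loc})$ and $h^\nu$ is bounded in $L^\infty(0,T;L^2_{loc})$. This gives the limits $v_\infty\ge0$ and $u_\infty$ along a further subsequence.

By \eqref{total}, the first term in \eqref{u-h} tends to zero in $L^1((0,T)\times\RR)$, and $D$ is bounded in that space. If $\gamma\le\alpha+1$, then $v^{\gamma-\alpha}\le1+v$, and the Cauchy--Schwarz inequality shows that $u^\nu-h^\nu\to0$ in $L^1_{loc}$. In general, the same argument applies to $(u^\nu-h^\nu)\mathbf 1_{\{v^\nu\le2v_\sharp\}}$. The remaining part of $u^\nu-h^\nu$ equals $\nu\partial_x\zeta$, which tends to zero in $\mathcal D'$ by \eqref{zeta}.

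\smallskip
\emph{Step 3: the stability estimate.} Let $A\subset(0,T)$ be an open interval. By \eqref{uniform} and \eqref{equiv},
\[
\int_A\!\int_\RR\Big[\Theta(v^\nu-\bar v^{X^\nu})+Q_\flat(v^\nu)+|h^\nu-\bar u^{X^\nu}|^2\Big]dx\,dt\le\big(C\Ecal_0+o(1)\big)|A| .
\]
We use the following standard fact \cite[Theorem 2.34]{AFP}. Let $f:\RR\to[0,\infty]$ be convex and lower semicontinuous, with recession function $f^\infty$. For a Radon measure $m$ on an open set, with density $m_a$ and singular part $m_s$, the quantity
\[
\int f(m_a)\,dx\,dt+\int f^\infty\Big(\frac{dm_s}{d|m_s|}\Big)\,d|m_s|
\]
is lower semicontinuous under local weak-$*$ convergence.

Apply this to each of the three terms, with $Q_\flat=+\infty$ on $(-\infty,0]$. Since $\Theta^\infty(z)=|z|$, another use of \eqref{equiv} gives
\[
\int_A\!\int_\RR\eta\big((v_a,u_\infty)|\bar U^{X^\infty}\big)\,dx\,dt+v_s(A\times\RR)\le C\Ecal_0|A| ,
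\]
where $v_s$ is the singular part of $v_\infty$. As $A$ is arbitrary, the time marginal of $v_s$ has a bounded density. Thus $v_s$ disintegrates as $v_s(t,dx)\,dt$, and Lebesgue differentiation gives \eqref{limit}. This proves (ii).

\smallskip
\emph{Step 4: uniqueness.} By \eqref{tri},
\[
\int_\RR\eta(U^\nu|\bar U)\,dx\le C\int_\RR\eta\big(U^\nu|\bar U^{X^\nu}\big)\,dx+C\sum_{i\in\Scal}|X_i^\nu(t)-\s_it| .
\]
If $\Ecal_0=0$, the right side tends to zero uniformly on $[0,T]$, by \eqref{uniform} and \eqref{Lam}. In that case \eqref{limit} and \eqref{shift} also give $(v_\infty,u_\infty)=\bar U$. This proves (iii). \qed

\end{document}
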